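\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ave}{\operatorname*{Ave}}

\begin{document}
\begin{center}
{\Large \bf Sharp estimates for functions of perturbed operators with an arbitrary modulus of continuity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

We determine, up to absolute constants, how large the singular values of $f(A)-f(B)$ can be, given the modulus of continuity of $f$ and bounds for the singular values of $A-B$. Here $A$ and $B$ are self-adjoint operators on a separable Hilbert space. They may be unbounded, but $A-B$ is always bounded.

Let $\om$ be a quasi-concave function with $\om(0)=\om(0+)=0$. Thus $\om$ is positive and non-decreasing on $(0,\infty)$, and
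$$
v(t)=\om(t)/t
$$
is non-increasing. Every non-zero modulus of continuity is within a factor $2$ of such a function. The class $\Lambda_\om$ consists of the real functions on $\mathbb R$ for which
$$
\|f\|_\om=\sup_{x\ne y}\frac{|f(x)-f(y)|}{\om(|x-y|)}<\infty .
$$
We use the same notation for functions on subsets of $\mathbb R$. The operator $f(A)-f(B)$ is defined on the domain of $A$ and is replaced by its closure if it is bounded. The singular value $s_j(T)$, $j\ge1$, is the distance from $T$ to the operators of rank less than $j$. For unbounded $T$ we put $s_j(T)=\infty$. The letters $c,C$ stand for positive absolute constants.

Let $s=\{s_j\}_{j\ge1}$ be a non-negative non-increasing sequence with $s_1>0$, and let
$$
\si_j=(s_1+\dots+s_j)/j .
$$
Call a pair $A,B$ {\it $s$-admissible} if $s_j(A-B)\le s_j$ for all $j$. The problem is to find the best bound for $s_j(f(A)-f(B))$ over all $s$-admissible pairs and all $f$ with $\|f\|_\om\le1$.

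Examples of Yu.B.Farforovskaya, A.McIntosh and T.Kato show that a Lipschitz function need not be Lipschitz in the operator norm (see \cite{AP1} for the history). A.B.Aleksandrov and V.V.Peller \cite{AP1} proved that
\begin{equation}\label{AP}
\|f(A)-f(B)\|\le C\|f\|_\om\,\om^*(\|A-B\|),\qquad
\om^*(\de)=\de\int_\de^\infty\frac{\om(t)}{t^2}\,dt ,
\end{equation}
and in \cite{AP2} they obtained the bound $C\|f\|_\om\,\om^*(\si_j)$ for the $j$-th singular value.

If $\om^*\asymp\om$, then (\ref{AP}) is clearly sharp. The problem of its sharpness for other $\om$ was studied in \cite{AP3} and left open there. For bounded Lipschitz functions (\ref{AP}) gives $\de\log(2/\de)$ for $\de=\|A-B\|\le1$, whereas the example in \cite{AP3} reaches $\de\sqrt{\log(2/\de)}$. Correspondingly, the best constant in the operator H\"older inequality of order $\alpha$ was located between $c(1-\alpha)^{-1/2}$ and $C(1-\alpha)^{-1}$. I know of no later work that closes these gaps.

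Another line of results concerns $\om(t)=t$. D.Potapov and F.Sukochev \cite{PS} proved the Lipschitz estimate in the Schatten classes $S_p$, $1<p<\infty$. M.Caspers, D.Potapov, F.Sukochev and D.Zanin \cite{CPSZ} proved the weak type estimate conjectured by F.Nazarov and V.V.Peller \cite{NP}. This leads to the bound $C\sum_{k\ge0}\si_{2^kj}$, which is a form of the Calder\'on operator (see \cite{STZ}).

We show that for all $\om$, $s$ and $j$ the answer is
\begin{equation}\label{Psi}
\Psi_j=\sup_{m\ge0}\ \sum_{k=0}^m v(2^{m-k}\si_j)\,\si_{2^kj}.
\end{equation}
For constant $s$ this solves the problem of Aleksandrov and Peller: the estimate (\ref{AP}) is sharp for every $\om$. For general $s$ the upper bound improves both earlier ones, and it can be finite when both are infinite.

The proof uses one-sided versions of the balanced sequences in V.I.Ovchinnikov's description of interpolation orbits in couples of $L_p$ spaces \cite{O}. To reach arbitrary quasi-concave functions $\rho$, he expands an element as $\sum\rho(t_n)w_n$ along a sequence balanced for $\rho$, a device that goes back to K.Oskolkov and S.Janson \cite{J}. A summing inequality then shows that one operator cannot be extremal on all the terms, and a discrete model on such a sequence gives the converse. Our argument for the linear map $f\mapsto f(A)-f(B)$ has a similar outline. Along a balanced sequence both $\om$ and $v$ change at least geometrically. We use the condition on $v$ for the upper bound and the condition on $\om$ for the lower bound. The role of the Carl--Bennett summing inequality there resembles that of Lemma~2 below. The only deep result we quote is the theorem of \cite{CPSZ}.

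\bigskip
$1^o$. {\sc The method of means for Loewner matrices.}

For non-negative sequences $a=\{a_l\}_{l\ge0}$ and $b=\{b_k\}_{k\ge0}$ put
$$
[a,b]=\sup_{m\ge0}\sum_{k=0}^m a_{m-k}b_k .
$$
This expression is symmetric, monotone and subadditive in each argument, and $[a,b]\le\sup_l a_l\sum_k b_k$. If $a$ is non-increasing and $d$ is a positive integer, then
\begin{equation}\label{dil}
[a,\{b_{\lfloor k/d\rfloor}\}]\le d\,[a,b],
\end{equation}
because $m-k\ge\lfloor m/d\rfloor-\lfloor k/d\rfloor$ for $k\le m$.

In this section the Hilbert space $H$ is finite-dimensional. We write $\|T\|_p$ for the Schatten norms, $\|T\|_{(j)}=s_1(T)+\dots+s_j(T)$, and $n(\la,T)$ for the number of singular values greater than $\la$. Recall that
$$
n(\la,S+T)\le n(\la/2,S)+n(\la/2,T),\qquad n(\la,S+T)\le n(\la,S)+\rank T .
$$

Fix $\de>0$ and two families $\{E_p\}_{p\in\mathbb Z}$, $\{F_p\}_{p\in\mathbb Z}$, each consisting of mutually orthogonal projections with sum $I$. Put
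$$
A_\de=\sum_p p\de E_p,\qquad B_\de=\sum_p p\de F_p .
$$
Let $Z\subset\de\mathbb Z$ be the union of their spectra, and choose an integer $L\ge1$ with ${\rm diam}\,Z\le2^L\de$. A scalar matrix $M$ acts on operators by
$$
M\circ T=\sum_{p,q}M_{pq}E_pTF_q .
$$
The Loewner matrix $L_g$ of a real function $g$ on $Z$ has the entries
$$
(L_g)_{pq}=\frac{g(p\de)-g(q\de)}{(p-q)\de}\quad(p\ne q),\qquad (L_g)_{pp}=0 .
$$
We need three facts.

(i) $\|M\circ T\|_2\le\sup|M_{pq}|\,\|T\|_2$. For real $M$ we have $\tr((M\circ S)T^*)=\tr(S(M\circ T)^*)$.

(ii) If $M_{pq}=\langle x_p,y_q\rangle$ for Hilbert space vectors with $\|x_p\|\|y_q\|\le\gamma$, then $T\mapsto M\circ T$ has norm at most $\gamma$ in every unitarily invariant norm. This standard estimate applies if the rows of $M$ have $l_2$-norm at most $\gamma$. It also applies if $M_{pq}=\widehat\nu(p-q)$ for a measure $\nu$ of total variation at most $\gamma$.

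(iii) $\la\,n(\la,L_g\circ T)\le C\Lip(g)\|T\|_1$ for all $\la>0$.

Indeed, the theorem of \cite{CPSZ} states that
$$
\la\,n(\la,g(D)W-Wg(D))\le C\Lip(g)\|DW-WD\|_1
$$
for self-adjoint $D,W$ and Lipschitz $g$ on $\mathbb R$. To get (iii), extend $g$ to $\mathbb R$ with the same Lipschitz constant and take
$$
D=\begin{pmatrix}A_\de&0\\0&B_\de\end{pmatrix},\qquad
W=\begin{pmatrix}0&R\\R^*&0\end{pmatrix},\qquad
R=\sum_{p\ne q}\frac{E_pTF_q}{(p-q)\de}.
$$
Then $A_\de R-RB_\de=T-\sum E_pTF_p$ has trace norm at most $2\|T\|_1$, and $g(A_\de)R-Rg(B_\de)=L_g\circ T$.

The first lemma is a finite form of the expansion used in \cite{O}, written for the couple of bounded and Lipschitz functions.

\smallskip
\noindent{\bf Lemma 1.} \textsl{Let $\|f\|_\om\le1$ and $a_l=v(2^l\de)$. There are integers $0=l_0<l_1<\dots<l_N=L$ and functions $g_n$ on $Z$ such that $f={\rm const}+\sum_{n=0}^Ng_n$ on $Z$ and}
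$$
\Lip(g_n)\le5a_{l_n},\qquad |g_n|\le5a_{l_n}2^{l_n}\de,\qquad
\sum_{n:\ l_n\ge l}a_{l_n}\le3a_l\quad(l\ge0).
$$

\noindent{\it Proof.} Given $l_n<L$, let $l_{n+1}$ be the least $l\in(l_n,L]$ with $a_l\le a_{l_n}/2$, or $L$ if there is no such $l$. The numbers $a_{l_n}$ drop at least by half at each step except possibly the last, which gives the third inequality. Since $a_{l+1}\ge a_l/2$, we also have $a_{l_n}\le4a_{l_{n+1}}$.

Put $t_n=2^{l_n}\de$ and
$$
f_n(x)=\inf_y\,\bigl(f(y)+v(t_n)|x-y|\bigr).
$$
Then $\Lip(f_n)\le a_{l_n}$. The inequality $\om(r)\le\om(t_n)+v(t_n)r$ gives $0\le f-f_n\le\om(t_n)$. Take
$$
g_0=f-f_0,\qquad g_n=f_{n-1}-f_n\quad(0<n<N),\qquad g_N=f_{N-1}-\min_Zf_{N-1}.
$$
The Lipschitz bound for $g_0$ holds because $Z$ is $\de$-separated. The uniform bound for $g_N$ holds because ${\rm diam}\,Z\le t_N$. The other bounds follow directly from those for $f_n$. Lemma 1 is proved.

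\smallskip
Fix $j\le\dim H$ and isometries $\xi,\eta:\mathbb C^j\to H$, and put $Y=\xi\eta^*$. Note that $\|T\|_{(j)}$ is the maximum of $|\tr(TY^*)|$ over all such $Y$. For $J\subset\mathbb Z$ write $E_J=\sum_{p\in J}E_p$, $F_J=\sum_{p\in J}F_p$ and
$$
\mu(J)=\xi^*E_J\xi+\eta^*F_J\eta,\qquad\mu_p=\mu(\{p\}).
$$
Thus $\mu$ is a measure whose values are positive semidefinite $j\times j$ matrices, and $\mu(\mathbb Z)=2I$. For a matrix $x\ge0$ put
\begin{equation}\label{K}
K(\la,x)=\tr\min(x,\la)=\min_Q\bigl(\la\rank Q+\tr(Q^\perp x)\bigr),
\end{equation}
where $Q$ runs over the orthogonal projections and $Q^\perp=I-Q$. This is the K-functional of $x$ for the trace norm and the rank.

\smallskip
\noindent{\bf Definition 1.} \textit{Let $h\in\mathbb Z$. For $l\ge0$ denote by ${\cal D}_l$ the partition of $\mathbb Z$ into the intervals $[h+2^li,\,h+2^l(i+1))$, $i\in\mathbb Z$, and put}
$$
N_l(\la)=\sum_{J\in{\cal D}_l}K(\la,\mu(J)).
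$$

The dependence on $h$ is not shown in the notation. The next lemma is our summing inequality.

\smallskip
\noindent{\bf Lemma 2.} \textsl{We have $N_{l+1}(\la)\le N_l(\la)\le2j$ and $N_l(\la/2)\le N_{l+1}(\la)$. If $a,b$ are non-negative sequences and $a$ is non-increasing, then}
$$
\sum_{k,l\ge0}a_lb_k\bigl(N_l(2^{-k})-N_{l+1}(2^{-k})\bigr)\le2j\,[a,b].
$$

\noindent{\it Proof.} For $x,y\ge0$ formula (\ref{K}) gives
\begin{equation}\label{sub}
K(\la/2,x)+K(\la/2,y)\le K(\la,x+y)\le K(\la,x)+K(\la,y).
\end{equation}
On the left, use for both $x$ and $y$ the projection that is optimal for $x+y$. On the right, use for $x+y$ the supremum of the projections that are optimal for $x$ and for $y$. Together with $\tr\mu(\mathbb Z)=2j$ this proves the first assertions.

For $0<\theta<2j$ let
$$
S_\theta=\{(l,k):\ l,k\ge0,\quad N_{l+1}(2^{-k})\le\theta<N_l(2^{-k})\}.
$$
The double sum equals $\int_0^{2j}\sum_{(l,k)\in S_\theta}a_lb_k\,d\theta$. Each $k$ occurs in $S_\theta$ at most once. Only finitely many $k$ occur, since $N_0(\la)\to0$ as $\la\to0$. Suppose $S_\theta$ is not empty, and let $(l',m)$ be its element with the largest second coordinate. For any $(l,k)\in S_\theta$ we get
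$$
N_{l+1}(2^{-k})\le\theta<N_{l'}(2^{-m})\le N_{l'+m-k}(2^{-k}).
$$
Hence $l\ge l'+m-k\ge m-k$. So the integrand is at most $\sum_{k=0}^m a_{m-k}b_k\le[a,b]$. Lemma 2 is proved.

\smallskip
We now show that the differences of the functions $N_l$ control the block diagonal parts of $L_g\circ Y$. Discarding heavy atoms at the cost of a finite rank is an idea from the rank one argument in \cite{NP}. The spectral splitting of a matrix measure is in the spirit of the noncommutative Calder\'on--Zygmund decomposition \cite{P}.

\smallskip
\noindent{\bf Lemma 3.} \textsl{Let $\Lip(g)\le1$ and $W_l=\sum_{J\in{\cal D}_l}L_g\circ(E_JYF_J)$. Then for all $\la>0$}
$$
n(\la,W_l)\le\frac C\la\bigl(N_0(\la)-N_l(\la)\bigr)
+C\sum_{J\in{\cal D}_l}\tr\min\bigl(1,\la^{-2}\mu(J)^2\bigr).
$$

\noindent{\it Proof.} The terms of $W_l$ have orthogonal ranges, and so do their adjoints. Hence their counting functions add up. Fix $J\in{\cal D}_l$ and put
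$$
\Delta=\sum_{p\in J}K(\la,\mu_p)-K(\la,\mu(J)),\qquad
\kappa=\tr\min\bigl(1,\la^{-2}\mu(J)^2\bigr).
$$
By (\ref{sub}), $\Delta\ge0$. It suffices to show that
\begin{equation}\label{oneJ}
n(\la,L_g\circ(E_JYF_J))\le C(\Delta/\la+\kappa).
\end{equation}

Let $P$ be the spectral projection of $\mu(J)$ for $(\la/4,\infty)$. Then $\rank P\le16\kappa$. Write $E_JYF_J=Y'+Y''$, where
$$
Y'=(E_J\xi P^\perp)(F_J\eta P^\perp)^*,\qquad Y''=(E_J\xi P)(F_J\eta P)^* .
$$
By H\"older's inequality,
$$
\|Y'\|_2^2\le\|E_J\xi P^\perp\|_4^2\,\|F_J\eta P^\perp\|_4^2
\le\tr(P^\perp\mu(J)^2)\le\la^2\kappa .
$$
Hence (i) gives $n(\la/2,L_g\circ Y')\le4\kappa$.

For $p\in J$ let $Q_p$ be the spectral projection of $\mu_p$ for $(\la,\infty)$. Put $r_p=\rank Q_p$ and $\nu_p=\min(\mu_p,\la)$. Then $E_J\xi P=\xi_1+\xi_2$, where
$$
\xi_1=\sum_{p\in J}E_p\xi Q_p^\perp P,\qquad \xi_2=\sum_{p\in J}E_p\xi Q_pP .
$$
In the same way $F_J\eta P=\eta_1+\eta_2$, and so
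$$
Y''=\xi_1\eta_1^*+\xi_2(\eta_1+\eta_2)^*+\xi_1\eta_2^* .
$$
For any $T$ the range of $L_g\circ(\xi_2T)$ lies in the sum of the ranges of the operators $E_p\xi Q_p$, $p\in J$. Thus $L_g$ takes the second term to an operator of rank at most $\sum r_p$. Passing to adjoints gives the same for the third term. For the first term,
$$
\|\xi_1\eta_1^*\|_1\le\|\xi_1\|_2^2+\|\eta_1\|_2^2
=\sum_{p\in J}\tr(PQ_p^\perp\mu_pQ_p^\perp)\le\sum_{p\in J}\tr(P\nu_p).
$$
By (iii),
\begin{equation}\label{heavy}
n(\la/2,L_g\circ Y'')\le2\sum_{p\in J}r_p+\frac C\la\sum_{p\in J}\tr(P\nu_p).
\end{equation}

The positive matrix $P^\perp\mu_pQ_pP^\perp$ has rank at most $r_p$. Its norm is at most $\la/4$, because $\mu_pQ_p\le\mu(J)$. Since $\mu_pQ_p=(\mu_p-\nu_p)+\la Q_p$, it follows that
$$
\tr(P^\perp(\mu_p-\nu_p))+\la\tr(P^\perp Q_p)\le\la r_p/4 ,
$$
and both terms on the left are non-negative. Therefore
\begin{equation}\label{rp}
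\tr(P\nu_p)\ge\la\tr(PQ_p)\ge\tfrac34\la r_p
\end{equation}
and
$$
\tr\nu_p-\tr(P^\perp\mu_p)=\tr(P\nu_p)-\tr(P^\perp(\mu_p-\nu_p))\ge\tfrac23\tr(P\nu_p).
$$
Sum the last inequality over $p\in J$ and use $K(\la,\mu(J))\le\la\rank P+\tr(P^\perp\mu(J))$. We obtain
$$
\tfrac23\sum_{p\in J}\tr(P\nu_p)\le\Delta+\la\rank P\le\Delta+16\la\kappa .
$$
Together with (\ref{heavy}), (\ref{rp}) and the estimate for $Y'$, this gives (\ref{oneJ}). Lemma 3 is proved.

\smallskip
\noindent{\bf Lemma 4.} \textsl{Let $\|X\|\le\de$ and $s_{2^kj}(X)\le b_k\le\de$ for all $k\ge0$. Let $0\le l\le L$, $\Lip(g)\le1$ and $|g|\le2^l\de$. Then
$$
|\tr((L_g\circ X)Y^*)|\le Cj\de+C\Ave_h\sum_{k\ge0}b_{\lfloor k/2\rfloor}
\bigl(N_0(2^{-k})-N_{l+1}(2^{-k})\bigr),
$$
where the average is taken over $h=0,1,\dots,2^{L+1}-1$.}

\smallskip
\noindent{\it Proof.} For $l'\le L+1$ the proportion of those $h$ for which $p$ and $q$ lie in the same interval of ${\cal D}_{l'}$ is $(1-2^{-l'}|p-q|)_+$. Put
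$$
V(x)=2(1-|x|/2)_+-(1-|x|)_+,\qquad \phi(x)=(1-V(x))/x .
$$
Then
$$
L_g\circ Y=\Ave_h\,(2W_{l+1}-W_l)+M\circ Y,\qquad
M_{pq}=\frac{g(p\de)-g(q\de)}{2^l\de}\,\phi\Bigl(\frac{p-q}{2^l}\Bigr).
$$
The function $\phi$ vanishes on $[-1,1]$, and $\phi,\phi'\in L_2(\mathbb R)$. So $\phi$ is the Fourier transform of an integrable function. By (ii) and the bound for $|g|$ we have $\|M\circ Y\|_1\le Cj$. Hence $|\tr(X(M\circ Y)^*)|\le Cj\de$.

In view of (i) it remains to estimate $\tr(XW^*)$ for $W=W_{l'}$, $l'\in\{l,l+1\}$. Put $n_k=n(2^{-k},W)$. Then
$$
|\tr(XW^*)|\le\sum_is_i(X)s_i(W)=\int_0^\infty\sum_{i\le n(\la,W)}s_i(X)\,d\la
\le\sum_{k\in\mathbb Z}2^{-k}\sum_{i\le n_k}s_i(X).
$$
For $k<0$ we bound the inner sum by $n_k\de$. For $k\ge0$ we split it at $i=2^{\lfloor k/2\rfloor}j$ and bound it by $2^{k/2}j\de+n_kb_{\lfloor k/2\rfloor}$. Thus
$$
|\tr(XW^*)|\le4j\de+\de\sum_{k<0}2^{-k}n_k+\sum_{k\ge0}2^{-k}n_kb_{\lfloor k/2\rfloor}.
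$$
Insert the bound of Lemma 3 for $n_k$. Its second term contributes at most $Cj\de$, since $\sum_{k\in\mathbb Z}2^{-k}\min(1,4^kx^2)\le4x$ for $x\ge0$ and $\tr\mu(\mathbb Z)=2j$. Its first term vanishes for $k<0$, since $N_0(\la)=N_{l'}(\la)=2j$ for $\la\ge2$. For $k\ge0$ we use $N_{l'}\ge N_{l+1}$. Lemma 4 is proved.

\bigskip
$2^o$. {\sc The main theorem.}

\smallskip
\noindent{\bf Theorem.} \textsl{Let $\om$ be quasi-concave with $\om(0+)=0$. There is a function $f_\om$ with $\|f_\om\|_\om\le1$ such that the following holds for every sequence $s$, with $\Psi_j$ given by (\ref{Psi}).}

\textsl{(a) For every $f\in\Lambda_\om$, every $s$-admissible pair and every $j$,}
$$
s_j(f(A)-f(B))\le C\|f\|_\om\Psi_j .
$$

\textsl{(b) For every $j$, the supremum of $s_j(f_\om(A)-f_\om(B))$ over the $s$-admissible pairs of finite Hermitian matrices is at least $c\Psi_j$.}

\textsl{(c) There is one pair $A,B$ such that $s_j(A-B)\le\si_j$ and $s_j(f_\om(A)-f_\om(B))\ge c\Psi_j$ for all $j$.}

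\smallskip
If $s_j=\de$ for all $j$, then $\Psi_1=\sum_{l\ge0}2^{-l}\om(2^l\de)\asymp\om^*(\de)$. This gives the answer to the problem from \cite{AP3}.

\smallskip
\noindent{\bf Corollary 1.} \textsl{For every $\om$ and all $\de>0$,
$$
c\,\om^*(\de)\le\sup_{\|A-B\|\le\de}\|f_\om(A)-f_\om(B)\|\le C\om^*(\de).
$$
In particular, for some bounded Lipschitz function the supremum is of order $\de\log(2/\de)$ on $(0,1]$. The best constant in the operator H\"older inequality of order $\alpha\in(0,1)$ is of order $(1-\alpha)^{-1}$.}

\smallskip
Say that a bounded sequence belongs to an operator ideal if the corresponding diagonal operator does. Parts (a) and (c) identify the smallest ideal containing all the increments.

\smallskip
\noindent{\bf Corollary 2.} \textsl{Let ${\cal I},{\cal J}$ be two-sided ideals of bounded operators on $l_2$, and suppose that $s\in{\cal I}$ implies $\si\in{\cal I}$. The implication $A-B\in{\cal I}\Rightarrow f(A)-f(B)\in{\cal J}$ holds for all $f\in\Lambda_\om$ if and only if $\{\Psi_j\}\in{\cal J}$ for every $s\in{\cal I}$.}

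\smallskip
The hypothesis holds for ${\cal I}=S_p$, $p>1$. For ideals that fail it, such as $S_1$, parts (a) and (b) still give the sharp bound for each singular value, but we do not claim to identify the smallest $\cal J$.

\smallskip
{\bf Remark 1.} Let $\om(t)=t(1+\log_+t)^{-\alpha}$ and $s_j=(1+\log j)^{-\beta}$, where $0<\alpha,\beta<1$. Both $\om^*$ and $\sum_k\si_{2^k}$ are infinite, so the earlier bounds give nothing. Here $\Psi_1$ is comparable to $\sup_{m\ge1}m^{1-\alpha-\beta}$. Hence all the increments are bounded exactly when $\alpha+\beta\ge1$. The reversed order of the factors in (\ref{Psi}) matters: the series $\sum_kv(2^k\si_1)\si_{2^k}$ diverges when $\alpha+\beta=1$.

\smallskip
We divide the proof of the Theorem into four propositions.

\smallskip
\noindent{\bf Proposition 1.} \textsl{Part (a) holds.}

\smallskip
\noindent{\it Proof.} Let $\|f\|_\om\le1$, and suppose first that $j\le\dim H<\infty$. Put
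$$
X=A-B,\qquad\de=\si_j,\qquad a_l=v(2^l\de),\qquad b_k=\si_{2^kj}.
$$
Then $\Psi_j=[a,b]\ge\om(\de)$.

As in \cite{AP3}, we move the spectra to a $\de$-net. Let $E_p$ and $F_p$ be the spectral projections of $A$ and $B$ for $[p\de,(p+1)\de)$. Then $A=A_\de+A'$ and $B=B_\de+B'$, where $\|A'\|,\|B'\|\le\de$, $A'$ commutes with all $E_p$, and $B'$ commutes with all $F_q$. The operator $X_\de=A_\de-B_\de$ satisfies
$$
E_pX_\de F_q=(p-q)\de E_pF_q,\qquad \|X_\de\|_{(j)}\le3j\de .
$$
Hence
$$
f(A_\de)-f(B_\de)=L_f\circ X_\de=L_f\circ X-A'(L_f\circ I)+(L_f\circ I)B' .
$$
Also $L_f\circ I=M\circ X_\de$, where $M_{pq}=(L_f)_{pq}/((p-q)\de)$ for $p\ne q$ and $M_{pp}=0$. On $Z$ we have $\Lip(f)\le v(\de)$, so the rows of $M$ have $l_2$-norm at most $2v(\de)/\de$. By (ii), $\|L_f\circ I\|_{(j)}\le6jv(\de)$. The norms of $f(A)-f(A_\de)$ and $f(B)-f(B_\de)$ are at most $\om(\de)$. Therefore
\begin{equation}\label{lin}
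f(A)-f(B)=L_f\circ X+R,\qquad\|R\|_{(j)}\le14j\om(\de).
\end{equation}

Write $X=X_0+X_1$, where $X_1=\max(-\de,\min(X,\de))$. Since $s_j(X)\le\de$, we have $\|X_0\|_1\le j\de$. By (iii),
\begin{equation}\label{X0}
s_i(L_f\circ X_0)\le Cj\om(\de)/i\qquad(i\ge1).
\end{equation}

Expand $f$ by Lemma 1 and apply Lemma 4 to $X_1$ and $g_n/(5a_{l_n})$, with $l=l_n$. For every $Y=\xi\eta^*$ we get
$$
|\tr((L_f\circ X_1)Y^*)|\le C\sum_na_{l_n}\Bigl(j\de+\Ave_h\sum_{k\ge0}b_{\lfloor k/2\rfloor}
\sum_{l=0}^{l_n}\bigl(N_l(2^{-k})-N_{l+1}(2^{-k})\bigr)\Bigr).
$$
By the last inequality of Lemma 1 the right-hand side is at most
$$
Cj\om(\de)+C\Ave_h\sum_{k,l\ge0}a_lb_{\lfloor k/2\rfloor}\bigl(N_l(2^{-k})-N_{l+1}(2^{-k})\bigr).
$$
By Lemma 2 and (\ref{dil}) this is at most $Cj\Psi_j$. So $\|R+L_f\circ X_1\|_{(j)}\le Cj\Psi_j$. Take $i=\lceil j/2\rceil$. Since $2i-1\le j$, (\ref{lin}) and (\ref{X0}) give
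$$
s_j(f(A)-f(B))\le s_i(R+L_f\circ X_1)+s_i(L_f\circ X_0)\le C\Psi_j .
$$

In the general case we may assume $\Psi_j<\infty$. Then $\Psi_1\le j\Psi_j<\infty$, because $\si_1\ge\si_j$ and $\si_{2^k}\le j\si_{2^kj}$. The two inequalities $\|T\|\le C\Psi_1$ and $s_j(T)\le C\Psi_j$ are jointly preserved under strong convergence on a dense subspace. We pass to the limit three times.

For bounded $A,B$ use the $s$-admissible pairs $P_nAP_n$, $P_nBP_n$, where $P_n\uparrow I$ are projections of finite rank. For unbounded $A$ and bounded $f$ use $A_n=A\chi_{[-n,n]}(A)$ and $B_n=A_n-X$, which converge to $A$ and $B$ in the strong resolvent sense. For unbounded $f$ use the truncations $\max(-n,\min(f,n))$, whose increments converge on the domain of $A$. Proposition 1 is proved.

\smallskip
We turn to the lower bounds. A {\it chain} is a finite sequence $\tau_1>\dots>\tau_m>0$ with $\om(\tau_k)\ge3\om(\tau_{k+1})$. Since $v$ is non-increasing, a chain also satisfies $\tau_k\ge3\tau_{k+1}$. With a chain we associate a function $f$ on a finite Cantor set:
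\begin{equation}\label{cantor}
z(x)=\sum_{k=1}^mx_k\tau_k,\qquad f(z(x))=\frac13\sum_{k=1}^m(-1)^kx_k\om(\tau_k),\qquad x\in\{0,1\}^m .
\end{equation}

\noindent{\bf Proposition 2.} \textsl{The function (\ref{cantor}) satisfies $\|f\|_\om\le1$. Let $\tau_m\ge\beta_1\ge\dots\ge\beta_m\ge0$. There are Hermitian matrices $A,B$ of order $2^m$ with spectrum $\{z(x)\}$ such that
$$
\|f(A)-f(B)\|\ge\frac1{36}\sum_{k=1}^mv(\tau_k)\beta_k ,
$$
while $\|A-B\|\le\beta_1$ and $s_i(A-B)\le\beta_k$ for $2^{k-1}<i\le2^k$.}

\smallskip
\noindent{\it Proof.} For $x\ne y$ let $k=k(x,y)$ be the first position at which they differ. If $x_k=1$, then summing geometric series gives
$$
\frac{\tau_k}2\le z(x)-z(y)\le\frac{3\tau_k}2,\qquad
\frac{\om(\tau_k)}6\le(-1)^k\bigl(f(z(x))-f(z(y))\bigr)\le\frac{\om(\tau_k)}2 .
$$
Hence $\|f\|_\om\le1$ and
\begin{equation}\label{sign}
(-1)^k\,\frac{f(z(x))-f(z(y))}{z(x)-z(y)}\ge\frac{v(\tau_k)}9 .
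\end{equation}

Define a matrix $X$ by $X_{xx}=0$ and $X_{xy}=(-1)^k\beta_k2^{k-m-1}$, where $k=k(x,y)$. Equivalently,
$$
X=\frac12\sum_{k=1}^m(-1)^k\beta_k\,I^{\otimes(k-1)}\otimes\Theta\otimes\Bigl(\frac{I+\Theta}2\Bigr)^{\otimes(m-k)},
\qquad\Theta=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
The tensor products of the vectors $(1,1)$ and $(1,-1)$ form a basis of eigenvectors. In $2^{k-1}$ of them the last factor $(1,-1)$ is at position $k$. Their eigenvalue is
$$
\frac12\Bigl(-(-1)^k\beta_k+\sum_{i>k}(-1)^i\beta_i\Bigr),
$$
which has modulus at most $\beta_k$. The constant vector has an eigenvalue of modulus at most $\beta_1$. So the singular values of $X$ satisfy the bounds required of $A-B$.

Let $A$ be diagonal with the entries $z(x)$. Put $S_{xx}=0$ and
$$
S_{xy}=\frac{X_{xy}}{2(z(x)-z(y))}\qquad(x\ne y).
$$
The matrix $S$ is real and antisymmetric, and $2(AS-SA)=X$. For each $x$ there are $2^{m-k}$ points $y$ with $k(x,y)=k$. Hence $\sum_y|S_{xy}|\le\sum_k\beta_k/(2\tau_k)\le1$, and $\|S\|\le1$.

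The Cayley transform $U=2(I-S)^{-1}-I$ is unitary. Put $B=UAU^*$. For any matrix $G$,
$$
G-UGU^*=(I-S)^{-1}\,2(GS-SG)\,(I-S)^{-1}U^* .
$$
Here $\|(I-S)^{-1}\|\le1$ and $\|I-S\|^2\le2$. Taking $G=A$, we get $s_i(A-B)\le s_i(X)$. Taking $G=f(A)$, we get
$$
\|f(A)-f(B)\|\ge\|f(A)S-Sf(A)\| .
$$
By (\ref{sign}) the matrix on the right has non-negative entries, and each of its row sums is at least $\frac1{36}\sum_kv(\tau_k)\beta_k$. Applying it to the constant vector proves Proposition 2.

\smallskip
{\bf Remark 2.} Take $\om(t)=t$, $\tau_k=3^{-k}$ and $\beta_k=3^{-m}$. Up to the factor $1/3$, the function (\ref{cantor}) is $\sum x_k3^{-k}\mapsto\sum x_k(-3)^{-k}$, independently of $m$. So any Lipschitz extension of this one explicit function attains the order $\de\log(2/\de)$, already on matrices with $0\le A,B\le I$.

\smallskip
Put
$$
\Gamma_j=\sup\sum_{k=1}^mv(\tau_k)s_{2^kj},
$$
where the supremum is taken over all chains that consist of integer powers of $2$ and satisfy $\tau_m\ge\si_j$.

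\smallskip
\noindent{\bf Proposition 3.} \textsl{$\Psi_j\le20\,\om(\si_j)+4\Gamma_j$.}

\smallskip
\noindent{\it Proof.} Let $\de,a,b$ be as in Proposition 1, and put $b'_k=s_{2^{k+1}j}\le\de$. Splitting the sum that defines $\si_{2^kj}$ into dyadic blocks, we find
$$
b_k\le2^{1-k}\de+\sum_{i=0}^{k-2}2^{i+1-k}b'_i .
$$
The last sum is the convolution of $b'$ with a non-negative sequence of sum $1$. Hence $[a,b]\le4\om(\de)+[a,b']$.

Let $u_0$ be the least integer power of $2$ with $u_0\ge\de$. Let $u_{n+1}$ be the least integer power of $2$ with $\om(u_{n+1})\ge3\om(u_n)$, if there is one. Then $\om(u_n)\le2\cdot6^n\om(\de)$. Put $a'_n=v(u_n)$ if $u_n$ exists, and $a'_n=0$ otherwise.

Let $n=\lfloor l/4\rfloor$. If $u_n$ exists and $u_n\le2^l\de$, then $a_l\le a'_n$. In the other cases $\om(2^l\de)\le2\cdot6^n\om(\de)$, and so $a_l\le2^{1-n}a_0$. Thus
$$
a_l\le a'_{\lfloor l/4\rfloor}+2^{1-\lfloor l/4\rfloor}a_0 .
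$$
By (\ref{dil}) and symmetry, $[a,b']\le4[a',b']+16\om(\de)$.

If $u_m$ exists, then $u_m,\dots,u_0$ is a chain, and $\sum_{k=0}^ma'_{m-k}b'_k\le\Gamma_j$. Increasing $m$ beyond the last index of $\{u_n\}$ does not increase this sum, because $b'$ is non-increasing. Hence $[a',b']\le\Gamma_j$. Proposition 3 is proved.

\smallskip
\noindent{\bf Proposition 4.} \textsl{There is a function $f_\om$ with $\|f_\om\|_\om\le1$ for which parts (b) and (c) hold.}

\smallskip
\noindent{\it Proof.} Consider the following countable family of functions on finite sets. It contains the functions (\ref{cantor}) for all chains of integer powers of $2$. For every integer power $t$ of $2$ and every $N\ge1$ it also contains the zigzag function on $\{t,2t,\dots,2Nt\}$, equal to $\om(t)$ at the even multiples of $t$ and to $0$ at the odd ones. Every member has seminorm at most $1$.

Add a constant to each member so that its minimum is $0$. Its maximum is then at most $\om$ of the diameter of its domain. Translate the domains so that the distance between any two exceeds both their diameters. The resulting function $f$ on their union has $\|f\|_\om\le1$. Since $\om$ is subadditive, McShane's formula $f_\om(x)=\inf_y(f(y)+\om(|x-y|))$ extends it to $\mathbb R$ with the same bound. Any pair $A,B$ constructed for a member of the family gives the same increment for $f_\om$ after a common multiple of $I$ is added to $A$ and $B$.

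We prove (b). Take a chain from the definition of $\Gamma_j$, apply Proposition 2 with $\beta_k=s_{2^kj}$, and form the direct sum of $j$ copies of the resulting pair. This pair is $s$-admissible, and the $j$-th singular value of its increment is at least $\frac1{36}\sum v(\tau_k)s_{2^kj}$. So the supremum in (b) is at least $\Gamma_j/36$.

Next let $t$ be the power of $2$ in $(\si_j/4,\si_j/2]$, and put $d_i=\lfloor s_i/t\rfloor$ for $i\le j$. Then $\sum d_i\ge j\si_j/t-j\ge j$. The sequences $\{2pt\}_{p=1}^{d_i}$ and $\{(2p-1)t\}_{p=1}^{d_i}$ interlace. By the converse of the interlacing theorem \cite[Section 4.3]{HJ}, for $d_i\ge1$ they are the spectra of Hermitian matrices $A_i$ and $B_i$ of order $d_i$ whose difference is positive of rank one. Comparing traces gives $\|A_i-B_i\|=d_it\le s_i$. The direct sum of these pairs is $s$-admissible. For a zigzag function its increment is $\om(t)I$, on a space of dimension at least $j$. So the supremum in (b) is also at least $\om(\si_j)/4$. Now (b) follows from Proposition 3.

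We prove (c). A chain from the definition of $\Gamma_{2^r}$ will be called an $r$-chain. Its value is $\sum_k v(\tau_k)s_{2^{r+k}}$, and its $k$-th term has level $r+k$. If $r'\ge r$, the terms of level greater than $r'$ form an $r'$-chain, so they contribute at most $\Gamma_{2^{r'}}$. The remaining terms form an $r$-chain of value at most $(r'-r)\om(\si_{2^r})$. In particular, the numbers
$$
G_r=\sup_{r'\ge r}\Gamma_{2^{r'}}
$$
are either all finite or all infinite. We shall select a family of chains in which each level is used at most twice.

If the $G_r$ are infinite, select chains with disjoint sets of levels whose values tend to infinity.

If they are finite, put $\rho_0=0$, and let $\rho_{n+1}$ be the least $r>\rho_n$ with $G_r\le G_{\rho_n}/2$. Suppose that $\rho_{n+1}$ exists and $G_{\rho_n}>0$. For $r=\rho_{n+1}-1$ we have $G_r>G_{\rho_n}/2\ge G_{r+1}$, so $\Gamma_{2^r}>G_{\rho_n}/2$. Select an $r$-chain of value greater than $G_{\rho_n}/2$. If $\rho_{n+2}$ exists, delete the terms of level greater than $\rho_{n+2}$. The value remains greater than $G_{\rho_n}/4$, and the levels then lie in $[\rho_{n+1},\rho_{n+2}]$. If the sequence $\{\rho_n\}$ ends with $\rho_N$, then $G_r>G_{\rho_N}/2$ for all $r$. In this case select, one after another, infinitely many further chains of value greater than $G_{\rho_N}/2$, each starting above all the levels already used.

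Each level is now used at most twice. In the finite case, for every $r$ with $G_r>0$ we have selected an $r'$-chain with $r'\ge r$ and value at least $G_r/4$.

For each selected $r$-chain take $2^r$ copies of the pair from Proposition~2 with $\beta_k=s_{2^{r+k}}/8$. Let $A^{(1)},B^{(1)}$ be the direct sum of all these pairs. The singular values of the summands of $A^{(1)}-B^{(1)}$ are dominated by a list in which level $i$ supplies at most $2^{i+1}$ entries, each equal to $s_{2^i}/8$. Order this list by levels. An entry of level $i$ then has position $p<2^{i+2}$, and
$$
s_{2^i}/8\le\si_{2^i}/8\le\si_{2^{i+3}}\le\si_{2p}.
$$
Hence $s_p(A^{(1)}-B^{(1)})\le\si_{2p}$ for all $p$. If the $G_r$ are infinite, the increment of $f_\om$ on this pair is unbounded. If they are finite, its singular value of index $2^r$ is at least $c\Gamma_{2^r}$ for every $r$.

Let $t_p$ be the power of $2$ in $(\si_{2p}/2,\si_{2p}]$. The zigzag functions with $N=1$ give a diagonal pair $A^{(2)},B^{(2)}$ whose difference has the entries $t_p\le\si_{2p}$ and whose increment has the entries $\om(t_p)\ge\om(\si_p)/4$.

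Put $A=A^{(1)}\oplus A^{(2)}$ and $B=B^{(1)}\oplus B^{(2)}$. Then $s_j(A-B)\le\si_{2\lceil j/2\rceil}\le\si_j$. By Proposition 3,
$$
s_{2^r}(f_\om(A)-f_\om(B))\ge c\Psi_{2^r}\qquad(r\ge0).
$$
Finally, if $2^{r-1}<j\le2^r$, then $\si_j\ge\si_{2^r}$ and $\si_{2^kj}\le2\si_{2^{k+r}}$, so that $\Psi_j\le2\Psi_{2^r}$. This gives (c) and completes the proof of Proposition 4 and of the Theorem.

\end{document}
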